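# Perpetual routing has a constant-factor approximation, and inventory routing does not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give constant-factor approximations in arbitrary metrics for both versions of the replenishment problem with fixed turnover times, answering the main approximability question of Bosman et al. Constant factors follow for weighted patrolling (continuous bamboo garden trimming) and for inventory routing with stationary demand. We also prove that when demand varies over time, inventory routing has no constant-factor approximation unless P = NP.

## 1. Problems and results

Let $(V\cup\{s\},d)$ be a finite rational metric with depot $s$. Write $n=|V|$ and $R=\max_v d(s,v)$. A *schedule* specifies a tour through $s$ for each day $0,1,2,\dots$

**Replenishment with fixed turnover times (RFTT).** Each client $v$ must be visited in every $\tau_v$ consecutive days, where $\tau_v$ is given in binary. MIN-AVG minimizes the long-run average tour length. MIN-MAX minimizes the longest tour.

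**Weighted patrolling.** The points have weights $w_v>0$, and one robot moves forever at unit speed. The latency of $v$ is the supremum of the lengths of time intervals containing no visit to $v$. The goal is to minimize the largest weighted latency.

**Inventory routing (IRP).** Clients have demands on the days of an explicitly given finite horizon, and the vehicle is uncapacitated. Goods delivered early to $v$ cost $h_v$ per unit per day to hold. The goal is to minimize routing plus holding cost. In the *stationary* version, every client consumes at a constant rate forever, and the objective is the long-run average cost.

### Previous results

Bosman, van Ee, Jiao, Marchetti-Spaccamela, Ravi and Stougie [1] introduced RFTT. They obtained constant factors on trees, and $O(\log n)$ and $O(\log\tau_{\max})$ in general metrics. They asked whether a constant is possible in general, and showed that synchronized schedules can lose a logarithmic factor. They also reduced pinwheel scheduling to RFTT; pinwheel scheduling is now known to be PSPACE-complete [2].

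For weighted patrolling, the best known ratios are $O(\log n)$ and $O(\log(w_{\max}/w_{\min}))$, due to Alamdari, Fata and Smith [3] and Gąsieniec et al. [4].

For IRP with horizon $T$, Fukunaga, Nikzad and Ravi [5] obtained a constant factor within a restricted class of periodic policies. For the unrestricted problem, Nagarajan and Shi [6] obtained $O(\log T/\log\log T)$, and Bosman and Olver [7] improved this to $O(\log\log\min(n,T))$. The latter result also gives a doubly logarithmic ratio for MIN-AVG with polynomially bounded turnover times. To my knowledge, only APX-hardness was known for IRP.

### New results

Let $\mathrm{LP}(\tau)$ be the value of the cut relaxation
$$\min\Big\{\sum_e d_ex_e:\ x\ge0,\quad x(\delta(S))\ge 2/\tau_v\ \text{ for all } v\in S\subseteq V\Big\}.$$
Averaging edge counts over days shows that it is a lower bound for both RFTT objectives. Max-flow min-cut gives $\mathrm{LP}(\tau)\ge 2d(s,v)/\tau_v$ for every $v$.

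**Theorem 1.** In every metric, deterministic polynomial-time algorithms find:

- **(a)** a feasible periodic schedule of average tour length at most $1800\,\mathrm{LP}(\tau)$;
- **(b)** a feasible schedule of period less than $2n$ whose tours all have length at most $18000\,\mathrm{LP}(\tau)+4R$.

Since the MIN-MAX optimum is at least $2R$, both objectives have constant-factor approximations. In (a) the period may be exponential, so the output is a polynomial-size description from which the tour of any given day can be computed in polynomial time. The constants are not optimized.

**Corollary 2.** Weighted patrolling and stationary IRP have polynomial-time constant-factor approximations in every metric.

**Theorem 3.** For every constant $\alpha$, it is NP-hard to approximate IRP within a factor $\alpha$, even if each client has a single unit of demand.

### Ideas and credit

The new step in Theorem 1 is an *overwriting* procedure. Each client in turn paints short initial segments of its fractional routes to the depot, after erasing the paint around it. It chooses a radius at which it paints at least twice as much as it erases, so the total cost telescopes. If old paint prevents a larger radius, all of that paint belongs to one earlier client, whose routes can serve the new one.

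This splits the LP solution into acyclic flows, which can be spread evenly over time without loss. Friggstad and Swamy [8] used rounding through acyclic flows in another routing problem. Lemma 5 uses the charging argument of shallow-light trees [9], and Lemma 9 is a Calderón–Zygmund stopping-time argument.

Theorem 3 uses a recursion in the spirit of Chuzhoy, Gupta, Naor and Sinha [10], with the subset gadgets of Lund and Yannakakis [11].

## 2. Rounding the LP

For a power of two $m$, an *$m$-block* is a set of days $\{jm,\dots,(j+1)m-1\}$. In this section all $\tau_v$ are powers of two, and $\mathrm{LP}=\mathrm{LP}(\tau)$. A schedule is *aligned* if it visits each $v$ in every $\tau_v$-block.

**Proposition 4.** An aligned schedule of period $T=\max_v\tau_v$ and average length at most $450\,\mathrm{LP}$ can be found in polynomial time, in the sense of Theorem 1(a).

Put $f_v=8/\tau_v$.

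### 2.1 Nearly straight fractional routes

We use the arborescence packing theorem of Bang-Jensen, Frank and Jackson [12], in the polynomial-time weighted form of Post and Swamy [13]:

> Let a digraph with root $s$ have nonnegative integer arc capacities, with in-capacity at least out-capacity at every other vertex. For any integer $K\ge0$, one can find in polynomial time out-arborescences rooted at $s$, not necessarily spanning, with weights summing to $K$ that respect the capacities. Each $v$ lies in arborescences of total weight at least $\min(K,\lambda(s,v))$, where $\lambda$ denotes the maximum flow value.

Take an optimal LP solution $x$ and give both orientations of each edge $e$ capacity $4x_e$. Then $\lambda(s,v)\ge f_v$. Clearing denominators and applying the theorem gives trees $F_i\ni s$ and weights $\gamma_i$ with
$$\sum_i\gamma_i\,d(F_i)\le 8\,\mathrm{LP},\qquad \sum_{i:\,v\in F_i}\gamma_i\ge f_v .$$

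**Lemma 5.** Given a tree $F\ni s$, one can construct a graph $H$ with $d(H)\le4d(F)$ and the following property. Every $v\in F$ has a simple path to $s$ in $H$ along which the length from $v$ to each vertex $q$ is at most $2d(v,q)$.

*Proof.* List the vertices in depth-first order as $p_0=s,p_1,p_2,\dots$. Then $\sum_jd(p_{j-1},p_j)\le2d(F)$.

To obtain the path of $p_j$, prepend the edge $p_jp_{j-1}$ to the path of $p_{j-1}$. If some vertex violates the required inequality, let $q$ be the last such vertex, and replace the portion from $p_j$ to $q$ by the edge $p_jq$. Now no vertex violates it.

Each shortcut reduces the length of the current path by more than the length of the new edge. The total reduction is at most the total length prepended, which is at most $2d(F)$. Let $H$ consist of all prepended edges and all shortcuts. ∎

Apply the lemma to each $F_i$ to get $H_i$ and paths $Q_{v,i}$. Choose weights $0\le\gamma_{v,i}\le\gamma_i$, zero unless $v\in F_i$, with $\sum_i\gamma_{v,i}=f_v$.

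Regard each edge of the complete graph as a segment of its length. The resulting space $X$, with its shortest-path metric, extends $d$. Write $B(v,\rho)$ for a closed ball in $X$. Let $\mu$ be the sum over $i$ of $\gamma_i$ times length measure on $H_i$. Then
$$\mu(X)\le32\,\mathrm{LP}.$$

For $0\le t\le d(v,s)$, let $q_{v,i}(t)$ be the first point of $Q_{v,i}$ at distance $t$ from $v$. We claim that
$$\text{the length of }Q_{v,i}\text{ from }v\text{ to }q_{v,i}(t)\text{ is at most }4t.\tag{1}$$
Indeed, the last vertex on this portion is within distance $t$ of $v$, so it is reached after length at most $2t$. The remaining part of an edge is a shortest path between two points of $B(v,t)$, so it also has length at most $2t$.

For $\rho\le d(v,s)$, define the *paint* of $v$ at radius $\rho$ to be the measure
$$\pi_{v,\rho}(Y)=\sum_i\gamma_{v,i}\,\big|\{t\in[0,\rho/2]:q_{v,i}(t)\in Y\}\big|,$$
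where $|\cdot|$ is Lebesgue measure. It has mass $f_v\rho/2$ and is supported in $B(v,\rho/2)$.

Along every edge, $d(v,\cdot)$ is piecewise linear with slopes $\pm1$. Hence $q_{v,i}$ is injective and piecewise of unit speed. It follows that $\pi_{v,\rho}\le\mu$.

### 2.2 Overwriting

Order the clients by nondecreasing $\tau_v$. Let $p(v)$ be a point nearest to $v$ among $s$ and the earlier clients, and put $r_v=d(v,p(v))$.

We process the clients in this order. We maintain a measure $\nu=\sum_u\nu_u$, initially zero, where $\nu_u$ is the surviving paint of $u$. Client $v$ is processed as follows.

1. The *candidate radii* are $2^{-j}r_v/4$ for $0\le j\le\lceil\log_2n\rceil$. A candidate $\rho$ is *sparse* if $\nu(B(v,\rho))\le f_v\rho/4$.
2. Let $\rho_v$ be the largest sparse candidate, or $0$ if there is none.
3. Erase all existing paint in $B(v,\rho_v)$, and set $\nu_v=\pi_{v,\rho_v}$.

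**Lemma 6.** $\sum_vf_v\rho_v\le128\,\mathrm{LP}$.

*Proof.* Step 3 preserves $\nu\le\mu$, because the new paint lies inside the erased ball. It removes mass at most $f_v\rho_v/4$ and adds mass $f_v\rho_v/2$. Therefore $\sum_v f_v\rho_v/4\le\mu(X)$. ∎

Call $v$ *direct* if $\rho_v=r_v/4$, and a *guest* otherwise. For a guest, let $\sigma_v$ be the smallest candidate greater than $\rho_v$. This radius is not sparse, and
$$\sigma_v\le r_v/4,\qquad \sigma_v\le2\rho_v+r_v/(4n).\tag{2}$$

**Lemma 7.** Every guest $v$ has an earlier client $u$, its *host*, and a number $t_v\in[0,\rho_u/2]$ such that
$$\sum_{i:\ q_{u,i}(t_v)\in B(v,\sigma_v)}\gamma_{u,i}\ \ge\ 1/\tau_v .$$

*Proof.* Consider the moment just before $v$ is processed, and let $B=B(v,\sigma_v)$. We first show that only one client has paint in $B$.

Suppose that $\nu_u(B)>0$ and $\nu_{u'}(B)>0$, with $u'$ earlier than $u$. Then $B$ contains a point of $B(u,\rho_u/2)$. It also contains a point outside $B(u,\rho_u)$, since the paint of $u'$ in that ball was erased. Thus $\rho_u/2<2\sigma_v$, and
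$$d(u,v)\le\rho_u/2+\sigma_v<3\sigma_v<r_v.$$
This contradicts the definition of $r_v$.

Since $\sigma_v$ is not sparse, a single earlier client $u$ therefore satisfies
$$\frac{f_v\sigma_v}4<\nu_u(B)\le\int_0^{\rho_u/2}\ \sum_{i:\ q_{u,i}(t)\in B}\gamma_{u,i}\ dt .$$
The integrand vanishes unless $|t-d(u,v)|\le\sigma_v$. So at some $t$ it is at least $f_v/8=1/\tau_v$. ∎

All these measures have piecewise constant densities, with polynomially many rational breakpoints of polynomial bit length. The radii, hosts and numbers $t_v$ can therefore be computed in polynomial time.

### 2.3 Scheduling the guests of one host

Fix a host $u$ with guest set $W_u$, and put
$$c_u=\tfrac52f_u\rho_u+\sum_{w\in W_u}2\sigma_w/\tau_w .$$

**Lemma 8.** One can assign eight closed walks through $u$ to each $\tau_u$-block of $[0,T)$, of total length at most $Tc_u$, with the following property. For each $w\in W_u$, every $\tau_w$-block contains a $\tau_u$-block one of whose walks visits $w$.

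*Proof.* Form an acyclic network consisting of a source copy of $u$, then the guests in order of $t_w$ (ties broken arbitrarily), then a sink copy of $u$. Include all forward arcs, with their metric lengths.

*A fractional flow.* By Lemma 7, choose $0\le y_{w,i}\le\gamma_{u,i}$ with $\sum_iy_{w,i}=1/\tau_w$, where $y_{w,i}>0$ only if $q_{u,i}(t_w)\in B(w,\sigma_w)$. For each $i$ and each $\theta\in[0,\gamma_{u,i})$, take the source–sink path through exactly the guests with $y_{w,i}>\theta$.

This path is a shortcut of the following walk: follow $Q_{u,i}$ to $q_{u,i}(\rho_u/2)$, making a round trip from $q_{u,i}(t_w)$ to each selected $w$, and then return directly to $u$. By (1), its length is at most $2\rho_u+\rho_u/2$, plus $2\sigma_w$ for each selected $w$.

Integrate over $\theta$ and sum over $i$. This gives a flow of value $8/\tau_u$ and cost at most $c_u$, with throughput exactly $1/\tau_w$ at each $w$.

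*Spreading it over time.* For each block $I\subseteq[0,T)$ with $|I|\ge\tau_u$, we construct an integral flow $z_I$ such that:

- its value is $8|I|/\tau_u$;
- its throughput is exactly $|I|/\tau_w$ at every guest with $\tau_w\le|I|$.

Recall that flow polytopes with integer arc capacities and prescribed integer throughputs are integral. Multiplying the fractional flow by $T$ therefore yields an integral $z_{[0,T)}$ of cost at most $Tc_u$.

Given $z_I$ with $|I|\ge2\tau_u$, the flow $z_I/2$ meets the requirements for a half of $I$, and these requirements are integers. So some integral flow $z'\le z_I$ meets them. Then $z_I-z'$ meets them too. Assign these two flows to the two halves of $I$. The total cost is unchanged.

When $|I|=\tau_u$, the flow has value eight. Since the network is acyclic, it decomposes into eight source–sink paths, which are closed walks through $u$. Every guest has $\tau_w\ge\tau_u$ and has throughput one in each $\tau_w$-block, which gives the required visits. ∎

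### 2.4 Proof of Proposition 4

Go through the clients in order. We give each $v$ one *service day* in each $\tau_v$-block, on which it is connected to the depot. Set $\tau_s=1$, and let every day be a service day of $s$.

- If $v$ is direct, take the first service day of $p(v)$ in the block, and add a round trip from $p(v)$ to $v$. This day exists because $\tau_{p(v)}\le\tau_v$.
- If $v$ is a guest, take the day on which the walk from Lemma 8 visits it.
- In either case, if $v$ is itself a host, run the eight walks of each $\tau_v$-block on the service day of $v$ in that block.

By induction, the closed walks of each day form a connected graph containing $s$. They can therefore be combined into one tour, and the resulting schedule is aligned.

A direct client costs $2r_v/\tau_v=f_v\rho_v$ per day on average. For a guest, (2) and $r_w/\tau_w\le\mathrm{LP}/2$ give
$$2\sigma_w/\tau_w\le f_w\rho_w/2+\mathrm{LP}/(4n).$$
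Adding the host terms $\frac52f_u\rho_u$ and using Lemma 6, the average length is at most
$$\tfrac72\sum_vf_v\rho_v+\tfrac14\mathrm{LP}\le450\,\mathrm{LP}.$$

To compute the tour of day $t$, we need only the flows $z_I$ for blocks containing $t \bmod T$. With a fixed deterministic splitting rule, this takes $O(\log T)$ flow computations per host. We then decide, in client order, who is served on day $t$:

- A guest is served exactly when its host is served and the host's current walks contain it.
- A direct client $v$ is served exactly when $p(v)$ is served and $t\bmod\tau_v<\tau_{p(v)}$. ∎

## 3. Balancing the days

**Lemma 9.** Let $T$ and all $\tau_v\le T$ be powers of two. An aligned schedule of period $T$ and average length $A$ can be converted into one whose tours all have length at most $10A+2R$. The running time is polynomial in $T$ and the input size.

*Proof.* Call a day *light* if its tour has length at most $2A$. By induction on powers of two $m\le T$, we construct an $m$-day schedule $S_m$ such that:

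- it is aligned for the clients with $\tau_v\le m$;
- every tour has length at most $10A+2R$;
- at least half of its days are light.

Take an $m$-block of the original schedule with average at most $A$. Call a sub-block *heavy* if its average exceeds $2A$. The maximal heavy sub-blocks are proper and disjoint, and together they cover at most $m/2$ days. All other days are light, and we keep their tours. For $m=1$ this completes the construction.

Let $I$ be a maximal heavy sub-block. Its parent block is not heavy, so the tours in $I$ have total length at most $4A|I|$. Replace them by $S_{|I|}$.

Concatenate the removed tours, and cut the resulting walk into equal pieces, one for each light day of $S_{|I|}$. Each piece has length at most $8A$. Add the clients of each piece to its light day, paying at most $2R$ more to join them to the depot. Every tour now has length at most $10A+2R$.

Consider a $\tau_v$-block with $\tau_v\le m$. If it lies inside some $I$, then $S_{|I|}$ serves $v$ in it. Otherwise it contains every $I$ that it meets, so its original visit to $v$ stays inside it. This completes the induction. Output $S_T$. ∎

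**Proof of Theorem 1.** Let $\tau'_v$ be the largest power of two with $2\tau'_v-1\le\tau_v$. Any $\tau_v$ consecutive days contain a $\tau'_v$-block, so a schedule aligned for $\tau'$ is feasible for $\tau$. Also $\tau'_v>\tau_v/4$, so $\mathrm{LP}(\tau')\le4\,\mathrm{LP}(\tau)$. Proposition 4 now gives (a).

For (b), let $T$ be the power of two in $[n,2n)$. Give each client with $\tau_v\ge T$ its own residue modulo $T$, and visit it on those days. This costs at most $2R$ per day. Apply Proposition 4 and Lemma 9 to the remaining clients, with turnover times $\tau'$. ∎

## 4. Proof of Corollary 2

**Patrolling.** Let $s$ be a point of largest weight, normalize $w_s=1$, and put $\tau_v=\lceil1/w_v\rceil$.

Consider a patrol of value $L$. Consecutive visits to $s$ are at most $L$ apart. So from its first visit to $s$ onward, the patrol can be cut into closed walks with durations in $[L,2L]$. Any $\tau_v$ consecutive walks last at least $L/w_v$, and hence visit $v$. The MIN-MAX optimum is therefore at most $2L$.

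Concatenate the tours of a $\beta$-approximate MIN-MAX schedule. The latency of $v$ is at most $(\tau_v+1)\cdot2\beta L\le6\beta L/w_v$. This is a $6\beta$-approximation.

**Stationary IRP.** Rescale so that each client starts empty and consumes one unit per day, with holding rate $h_v>0$. A stretch of $g$ days supplied by one visit incurs holding cost at least $h_vg(g-1)/2$.

Suppose that $v$ is visited on a fraction $\phi_v$ of the first $m$ days. By convexity, its average holding cost over those days is at least $h_v(1/\phi_v-1)/2$. So the optimum is at least the value of the convex program
$$\min\Big\{\sum_ed_ex_e+\sum_v\frac{h_v}2\Big(\frac1{\phi_v}-1\Big):\ x\ge0,\ \ 0<\phi_v\le1,\ \ x(\delta(S))\ge2\phi_v\ \ (v\in S\subseteq V)\Big\}.$$
Comparison with a solution having $\phi\equiv1$ bounds each $1/\phi_v$ by a number of polynomial bit length. The ellipsoid method therefore finds a 2-approximate solution in polynomial time.

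Set $\tau_v=\lfloor1/\phi_v\rfloor$, so that $\mathrm{LP}(\tau)\le2\sum_ed_ex_e$. Use the schedule of Theorem 1(a), and deliver just enough to last until the next service day. All gaps are at most $\tau_v$, so the average holding cost of $v$ is at most $h_v(1/\phi_v-1)/2$. ∎

## 5. Hardness of inventory routing

Notation in this section is independent of Sections 2–4. We first prove hardness for clients that must be visited within time windows, using a construction that can be iterated. Each iteration increases the gap by a fixed amount. We then simulate the windows with holding costs.

### 5.1 Two ingredients

A *Label Cover* instance consists of a bipartite graph, an alphabet $\Sigma$, and a map $\pi_{yz}:\Sigma\to\Sigma$ for each edge $yz$, with $y$ on the left. A labeling $\lambda$ satisfies $yz$ if $\pi_{yz}(\lambda(y))=\lambda(z)$. The PCP theorem and parallel repetition [14, 15] give the following:

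> For every $\delta>0$ there are constants $|\Sigma|$ and $D$ such that, on $D$-regular bipartite graphs, it is NP-hard to distinguish satisfiable instances (YES) from instances in which no labeling satisfies more than a $\delta$ fraction of the edges (NO).

The usual instances are biregular with constant degrees. Cloning vertices equalizes the two degrees without changing the value.

We also need a sampler with large girth.

**Lemma 10.** For all $q\ge1$ and $\eta\in(0,1)$ there is an integer $\ell$ with the following property. For all $\chi,g\ge1$ there are an integer $Z$ and lists $\mathcal H_1,\dots,\mathcal H_\chi$ of tuples in $[Z]^q$ such that:

1. In each list, each value occurs at most $2\ell$ times in each coordinate.
2. For all $S_1,\dots,S_q\subseteq[Z]$, each list has at least $\big(\prod_j\frac{|S_j|}Z-\eta\big)\ell Z$ tuples in $S_1\times\dots\times S_q$.
3. The bipartite multigraph joining every tuple of every list to its $q$ entries has no cycle of length at most $2g$.

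*Proof.* Choose $\ell$ with $\eta^2\ell/2\ge q$ and $qe^{-\ell/3}\le\eta/8$. Draw $\ell Z$ independent uniform tuples for each list, and let $Z\to\infty$.

By Hoeffding's inequality, property 2 holds with $\eta/2$ in place of $\eta$, except with probability at most $\chi2^{qZ}e^{-\eta^2\ell Z/2}=o(1)$.

The expected number of cycles of length at most $2g$ is at most $\sum_{j\le g}(\chi\ell q^2)^j$, which does not depend on $Z$. So with probability $1-o(1)$, at most $\eta\ell Z/4$ tuples lie on such cycles.

Call a tuple *crowded* if, in some coordinate, it agrees with at least $2\ell$ other tuples of its list. By Chernoff's bound, this has probability at most $qe^{-\ell/3}\le\eta/8$. By Markov's inequality and the independence of the lists, with probability at least $2^{-\chi}$ every list has at most $\eta\ell Z/4$ crowded tuples.

For large $Z$, all three events occur together with positive probability. Delete the crowded tuples and the tuples on short cycles. ∎

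We use the lemma only with constant parameters. The lists are therefore fixed finite objects, and the reduction is deterministic.

### 5.2 The amplification lemma

A *window instance* $I$ consists of:

- a graph $G$ and positive integers $N$ and $T$;
- a set of terminal vertices, each with a window that is an interval of the $T$ days;
- a partition of $E(G)$ into $NT$ *classes* of a common size $\kappa$.

A *cover* chooses a subgraph $F_t$ for each day, so that every terminal lies in $F_t$ for some $t$ in its window. Isolated vertices are allowed. The cost of the cover is
$$\sum_t\big(|E(F_t)|+N\cdot\operatorname{comp}(F_t)\big),$$
where $\operatorname{comp}$ counts connected components. Let $\operatorname{val}(I)$ be the minimum cost divided by $NT$.

A cover is *perfect* if each $F_t$ is connected with exactly $N$ edges, and their union contains an edge of every class.

Fix an integer $C\ge1$. Take a Label Cover instance $\Phi$ on $n_0$ vertices with $\delta=1/(256C^2)$, and put
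$$\eta=4^{-4C}/2,\qquad\varepsilon=\eta\,2^{-|\Sigma|}/48 .$$

**Lemma 11.** Suppose that $N$, $\kappa$ and the maximum degree of $I$ are bounded by constants. In polynomial time, one can construct a window instance $I'$, for which these parameters are again bounded by constants, such that:

- if $\Phi$ is YES and $I$ has a perfect cover, then $I'$ has a perfect cover;
- if $\Phi$ is NO, then $\operatorname{val}(I')\ge\min\{C,\operatorname{val}(I)+\varepsilon\}$.

The essential point is that $\varepsilon$ does not depend on $I$. We prove the lemma in Sections 5.3 and 5.4.

### 5.3 Construction and completeness

Let $q=2\kappa|\Sigma|$ and take $\ell$ from Lemma 10. Set
$$M=2\ell D2^{|\Sigma|}+1,\qquad N'=NM,\qquad g=4N'.$$

**Gadgets.** A *cell* is a pair $(y,K)$, where $y$ is a vertex of $\Phi$ and $K$ is a class. Two cells are adjacent if their vertices are equal or adjacent, and their classes are equal or contain edges with a common endpoint. This graph on cells has constant degree.

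A *gadget* is a triple $(K,yz,A)$, where $K$ is a class, $yz$ is an edge of $\Phi$, and $A\subseteq\Sigma$. Its cells are $(y,K)$ and $(z,K)$. Two gadgets are *near* if they have cells at distance at most $g$.

Greedily color the gadgets with a constant number $\chi$ of colors, so that distinct near gadgets get different colors. Take $Z$ and the lists from Lemma 10.

**Copies.** Make a copy $c=(y,i)$ of $I$ for each vertex $y$ of $\Phi$ and each $i\in[Z]$. Give each copy its own interval of $T$ days, and shift its windows into that interval. There are $T'=n_0ZT$ days in total. Call the copied vertices *old*.

In each copy $c$, replace each edge $e$ by internally disjoint paths $P(c,e,a)$ of length $M$, one for each $a\in\Sigma$. Call these paths *strands*.

For each copy $c$, class $K$ and $j\in[M]$, the $j$-th edges of the strands $P(c,e,a)$ with $e\in K$ and $a\in\Sigma$ form a new class. There are $N'T'$ new classes, each of size $\kappa|\Sigma|$.

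**Tests.** For each gadget $(K,yz,A)$ and each tuple in the list of its color, create a *test* as follows. Index the $q$ coordinates by $\{y,z\}\times K\times\Sigma$. An entry $i$ in coordinate $(v,e,a)$ names the strand $P((v,i),e,a)$. The test consists of the strands named by the coordinates
$$(y,e,a)\ \text{ with }\pi_{yz}(a)\in A,\qquad\text{and}\qquad(z,e,b)\ \text{ with }b\notin A.\tag{3}$$

By property 1, each strand belongs to at most $2\ell D2^{|\Sigma|}=M-1$ tests. For each test, choose a previously unchosen internal vertex on each of its strands. Identify these vertices into one *new terminal*, whose window consists of all $T'$ days.

This defines $I'$ and its graph $G'$, which has constant maximum degree. By property 3, the entries of a tuple are distinct, so no two vertices of the same copy are identified.

**Completeness.** Let $\lambda$ satisfy $\Phi$. In each copy $(y,i)$, use the perfect cover of $I$, replacing each edge $e$ by its strand with label $\lambda(y)$. Each day's subgraph is connected with $N'$ edges. Every new class is met, and every old terminal is covered.

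Consider a test of the gadget $(K,yz,A)$. The perfect cover of $I$ uses some $e\in K$. Either $\pi_{yz}(\lambda(y))\in A$ or $\lambda(z)\notin A$. In both cases a strand of the test is used, so its terminal is covered.

### 5.4 Soundness

**Claim A.** A path in $G'$ that joins distinct vertices of a copy $c$, and uses no edge of $c$, has length at least $g$.

*Proof.* Suppose it is shorter. Assign the cell $(y,K)$ to the edges of each strand $P((y,i),e,a)$ with $e\in K$. Edges that share a vertex have equal or adjacent cells. So the new terminals on the path, of which there are at most $g$, come from pairwise near gadgets. By the coloring, they correspond to distinct members of the lists.

Both ends of the path are new terminals, since each lies in two copies. Consider the bipartite graph joining the new terminals on the path to the copies that contain them. In this graph, the path connects two distinct neighbors of $c$ while avoiding $c$. Hence there is a cycle of length at most $2g$.

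Map each terminal to its tuple, and each copy $(y,i)$ to $i$. This map is injective on edges. So the multigraph in property 3 has a closed trail of length at most $2g$, a contradiction. ∎

Put $U=NT'=n_0ZNT$, so that $N'T'=MU$.

**Claim B.** Suppose $\Phi$ is NO. For every set $\mathcal P$ of at most $CU$ strands, at least $\eta\ell DU/8$ tests contain no strand of $\mathcal P$.

*Proof.* Let $p(y,e,a)$ be the fraction of $i\in[Z]$ with $P((y,i),e,a)\in\mathcal P$. Define
$$m(y,K)=\sum_{e\in K,\,a\in\Sigma}p(y,e,a),\qquad\Lambda(y,K)=\{a:\ p(y,e,a)>\tfrac12\text{ for some }e\in K\}.$$
Then $|\Lambda(y,K)|\le2m(y,K)$, and the average of $m$ over all cells is at most $C$. By regularity and Markov's inequality, at least half of the pairs $(K,yz)$ satisfy
$$m(y,K)+m(z,K)\le4C.\tag{4}$$

Fix $K$, and label each vertex by a uniformly random element of its set $\Lambda$, when that set is nonempty. Consider an edge that satisfies (4) and has $\pi_{yz}(\Lambda(y,K))\cap\Lambda(z,K)\ne\emptyset$. The labeling satisfies it with probability at least $1/(64C^2)$. So such edges form at most a $64C^2\delta=1/4$ fraction of all edges.

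Thus at least a quarter of the $NTn_0D/2$ pairs satisfy (4) and have $\pi_{yz}(\Lambda(y,K))\cap\Lambda(z,K)=\emptyset$. For each such pair, take the gadget with $A=\Lambda(z,K)$. Every coordinate in (3) then has $p\le1/2$.

The tuples whose tests would avoid $\mathcal P$ form a product set. Since $1-p\ge4^{-p}$ on $[0,1/2]$, its density is at least $4^{-4C}=2\eta$. By property 2, the gadget has at least $\eta\ell Z$ tests avoiding $\mathcal P$. Summing over the pairs proves the claim. ∎

Now let $\Phi$ be NO, and let $(F_t)$ be a cover of $I'$ of cost at most $CMU$. If there is no such cover, then $\operatorname{val}(I')\ge C$ and we are done.

For a day $t$ belonging to copy $c$, call a strand *full on day $t$* if it belongs to $c$ and is contained in $F_t$. Define a subgraph $J_t$ of $G$ as follows. Its vertices are the old vertices of $c$ that lie in $F_t$. Its edges are those that have a full strand on day $t$. Over the days of any one copy, the graphs $J_t$ form a cover of $I$.

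Let $x_t$ be the number of new terminals in $F_t$ that lie on no strand full on day $t$.

**Claim C.** $\ |E(F_t)|+N'\operatorname{comp}(F_t)\ \ge\ M\big(|E(J_t)|+N\operatorname{comp}(J_t)\big)+x_t/2$.

*Proof.* Both sides are additive over the components of $F_t$, so assume that $F_t$ is connected. Let $b$ count its edges outside full strands, and put $j=\operatorname{comp}(J_t)$. It suffices to show that
$$b+N'\ge jN'+x_t/2.$$

Root a spanning tree of $F_t$, choosing an old vertex as the root if $j\ge1$. For each non-root terminal counted by $x_t$, the edge to its parent lies outside the full strands. Hence $x_t\le b+1$ if $j=0$, and $x_t\le b$ if $j\ge1$. This settles the cases $j\le1$.

Let $j\ge2$, and let $F^c$ be the intersection of $F_t$ with the copy $c$. Within $F^c$, old vertices can be connected only through full strands. So $F^c$ has at least $j$ components. By Claim A, these components are pairwise at distance at least $g$ in $F_t$.

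From each of them, take a shortest path in $F_t$ to the union of the others. Such a path uses no edge of $c$. The initial segments of $g/2$ edges of these paths are pairwise edge-disjoint, since otherwise two components would be at distance less than $g$. Therefore $b\ge jg/2=2jN'$. Averaging this with $b\ge x_t$ finishes the proof. ∎

Let $\mathcal P$ be the set of strands that are full on some day. Each strand has $M$ edges, so $|\mathcal P|\le CU$. A new terminal lies only on the strands of its own test, and it must be covered on some day. Claim B therefore gives $\sum_tx_t\ge\eta\ell DU/8$.

Sum Claim C over all days. The cost of the cover is at least
$$MU\operatorname{val}(I)+\eta\ell DU/16\ \ge\ MU\big(\operatorname{val}(I)+\varepsilon\big),$$
where we used $M\le3\ell D2^{|\Sigma|}$. This proves Lemma 11. ∎

### 5.5 Proof of Theorem 3

Start with a single edge, one terminal endpoint, and $N=T=\kappa=1$. This instance has a perfect cover. Apply Lemma 11 a constant number $k=\lceil C/\varepsilon\rceil$ of times. In polynomial time we obtain an instance, with parameters now called $N$ and $T$, that has a perfect cover if $\Phi$ is YES and has value at least $C$ if $\Phi$ is NO.

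**The metric.** Give the edges of the graph length one, and join a depot to every vertex by an edge of length $N$. Take the shortest-path metric, with the $n$ terminals as clients.

A perfect cover gives tours of total length at most $4NT$, by doubling each day's subgraph and one depot edge. Conversely, tours that respect the windows give a cover of no greater cost. To see this, expand them into walks in the graph and delete the depot. Each remaining component was entered through a depot edge, which pays for it.

**The holding costs.** Let $Q_j$ be the number of copies made in step $j$, and let $Q=\max_jQ_j$. A day is a string $(t_1,\dots,t_k)$ with $0\le t_j<Q_j$. A terminal created in step $j$ has a window obtained by fixing $t_{j+1},\dots,t_k$. Copies of the initial terminal have $j=0$.

Put $B=2nQCNT$, and place the day $(t_1,\dots,t_k)$ at time $\sum_jt_jB^j$. The horizon remains polynomial. Give each terminal from step $j$ one unit of demand on the last day of its window, and holding rate $1/(2nQB^j)$.

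Its window spans at most $2QB^j$ time units. So serving all terminals within their windows incurs total holding cost at most $1$.

Every placed day before the window is at least $B^{j+1}$ time units before the deadline. Delivering on such a day costs at least $B/(2nQ)=CNT$. Tours at unplaced times can be postponed to the next placed day at no extra cost, because all deadlines are on placed days.

The IRP optimum is therefore at most $4NT+1\le5NT$ if $\Phi$ is YES, and at least $CNT$ if $\Phi$ is NO. Taking $C>5\alpha$ proves the theorem. ∎

Whether the $O(\log\log n)$ ratio of [7] is the exact order of approximability of IRP remains open.
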